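\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\F}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\R}{\mathbb R}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ind}{\operatorname{ind}}

\title{Smooth taut foliations and fibered hyperbolic two-bridge links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, outside an explicit list, a hyperbolic Dehn surgery on a fibered hyperbolic two-bridge link supports a co-orientable taut foliation of class $C^\infty$ if and only if it is not an $L$-space. Some exceptions are necessary: infinitely many non-$L$-spaces in the list have no such foliation of class $C^2$. The main tool is a general smoothing theorem. If a closed hyperbolic $3$-manifold has a co-orientable taut foliation with one leaf that is neither a plane nor an annulus, then it has a smooth one.
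\end{abstract}

\maketitle

\section{Introduction}

Much of the current work on taut foliations is guided by the following conjecture of Boyer--Gordon--Watson \cite{BGW} and Juh\'asz \cite{Juh}.

\begin{conj}[$L$-space conjecture]
Let $M$ be an irreducible rational homology sphere. Then $M$ supports a co-orientable taut foliation if and only if it is not an $L$-space, if and only if $\pi_1(M)$ is left-orderable.
\end{conj}

It is known that $L$-spaces have no co-orientable taut foliations \cite{OS,Bow,KR}. Santoro \cite{San} proved the converse for all surgeries on fibered hyperbolic two-bridge links. He showed that, up to mirroring, the only such links with non-trivial $L$-space surgeries are the links $L_n=L(2,-2,-2n)$ for $n\ge1$, and that the $(r,s)$-surgery on $L_n$ is an $L$-space exactly when $r,s\ge n$. The link $L_1$ is the Whitehead link. Santoro and Zhou \cite{SZ}, using work of Lyu \cite{Lyu}, have since extended the equivalence to all two-bridge links outside one two-parameter family.

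These foliations are built from branched surfaces, and transversely they are only continuous. This is a real restriction: Brittenham, Naimi and Roberts \cite{BNR} found graph manifolds having Reebless foliations of class $C^0$ but no smooth ones. Gabai \cite{Gab} constructed smooth taut foliations on all hyperbolic manifolds with $b_1>0$, but his method does not apply to rational homology spheres. Our main theorem raises the regularity in Santoro's theorem from $C^0$ to $C^\infty$.

\begin{thm}\label{main}
Let $L$ be a fibered hyperbolic two-bridge link and let $M$ be a hyperbolic manifold obtained as $(r,s)$-surgery on $L$. Then $M$ supports a co-orientable taut foliation of class $C^\infty$ if and only if it is not an $L$-space, except possibly when, up to mirroring and exchanging the components,
\begin{itemize}
\item[(E1)] $L$ is $L_1$ or $L(2,2,2)$, and $r$ and $s$ are both integers;
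\item[(E2)] $L=L_n$ and $(r,s)=(n-\frac1q,m)$ for integers $q\ge1$ and $m\ge n$;
\item[(E3)] $M$ is homeomorphic to the $(\frac12,\frac12)$-surgery on $L_1$ or to the $(\frac32,\frac32)$-surgery on $L_2$.
\end{itemize}
\end{thm}

\begin{cor}
Let $L$ be a fibered hyperbolic two-bridge link other than $L(2,2,2)$, the links $L_n$ and their mirrors. Then every hyperbolic surgery on $L$ supports a smooth co-orientable taut foliation.
\end{cor}

One would like to have no exceptions at all, but that statement is false.

\begin{thm}\label{rigid}
For all integers $m\ge5$ and $n\le-1$, the $(m,n)$-surgery on the Whitehead link supports no co-orientable taut foliation of class $C^2$.
\end{thm}

These manifolds are not $L$-spaces, and they are exactly the hyperbolic integer surgeries on $L_1$ with coefficients of opposite signs \cite{MP}. In that quadrant the answer is therefore complete.

\begin{cor}
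Let $M$ be a hyperbolic $(r,s)$-surgery on the Whitehead link with $rs<0$. Then $M$ has a co-orientable taut foliation of class $C^\infty$ if and only if it has one of class $C^2$, if and only if $r$ and $s$ are not both integers.
\end{cor}

\begin{rem}
We do not decide the other cases of (E1)--(E3), and we do not treat non-hyperbolic surgeries. We have no reason to think that (E3) is a true exception.
\end{rem}

Theorem \ref{main} rests on the following result, which is not specific to surgeries.

\begin{thm}\label{smooth}
Let $M$ be a closed orientable hyperbolic $3$-manifold with a co-orientable taut foliation of class $C^0$. If some leaf has non-cyclic fundamental group, then $M$ supports a co-orientable taut foliation of class $C^\infty$.
\end{thm}

The strategy of smoothing a foliation away from some holes and then moving the holes along the leaves is in the spirit of Thurston \cite{Th2} and Meigniez \cite{Mei}. The use of genus to absorb holonomy is classical; see \cite{Gab}. The point here is that a single non-cyclic leaf lets one create genus in every leaf.

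\medskip
\noindent\textbf{Structure of the paper.} Section \ref{sec:back} collects what we need from \cite{San}. Section \ref{sec:smooth} proves Theorem \ref{smooth}. In Section \ref{sec:leaves} we find non-cyclic leaves by an index count on branched surfaces and prove Theorem \ref{main}. Section \ref{sec:rigid} proves Theorem \ref{rigid}.

\section{Background on two-bridge links and branched surfaces}\label{sec:back}

We write $L(a_1,\dots,a_n)$ for the two-bridge link with fraction $a_1+1/(a_2+\cdots)$. Its two components are exchanged by an isotopy.

A side of a sector of a branched surface is \emph{inward} or \emph{outward} according to the cusp direction. A \emph{sink disc} is a disc sector with no outward side.

Let $X$ be the exterior of a fibered link with fiber $S$. Disjoint arcs $\alpha_1,\dots,\alpha_d\subset S$ sweep out product discs in $X$, and a choice of co-orientations makes the union of $S$ and these discs a branched surface $B$. This construction goes back to Roberts \cite{Rob}. We call $B$ \emph{fibered} if it has no sink discs, every component of $\partial S$ meets an arc, and $S\setminus\bigcup\alpha_i$ has no disc components.

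The exterior of $B$ is then the product $(S\setminus\bigcup\alpha_i)\times I$. On each boundary torus $T_i$, the branched surface induces an oriented train track $\tau_i$. The complementary regions of these tracks are bigons, $2d$ in total. The \emph{Seifert slope} $p/q$ on $T_i$ is the class $p\mu+q\lambda$, where $\mu$ is the meridian, $\lambda=S\cap T_i$ and $q>0$. A slope is \emph{realised} if it is the class of a positive weight system on $\tau_i$.

Let $\cL$ be obtained from $L(2,-2,-2n)$ by replacing the last twist region with a crossing circle, and let $\cL'$ be the three-component link of \cite[Section 3.7]{San}. Both are fibered, with $\chi(S)=-3$.

\begin{thm}[{\cite[Sections 3.4--3.8]{San}}]\label{santoro}
\leavevmode
\begin{enumerate}
\item Let $L$ be a fibered hyperbolic two-bridge link other than $L(2,2,2)$, the links $L_n$ and their mirrors. Every rational surgery on $L$ is a filling along a multislope realised by a fibered branched surface with either $d=2$ and $\chi(S)\le-4$, or $d\le5$ and $\chi(S)=-6$.
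\item There are fibered branched surfaces realising all rational Seifert multislopes in the following boxes.
\[
\begin{array}{l|l|l}
B_1& L_1\text{ and }L(-2,-2,-2)&(-\infty,1)\times(-\infty,1)\\
B_2& L_1&(-\infty,0)\times(0,\infty)\\
B_3& L(-2,-2,-2)&(-1,\infty)\times(-1,\infty)\\
B_4&\cL'&(-\infty,1)\times(0,\infty)\times(-\infty,0)\\
B_5&\cL'&(-\infty,1)\times(-\infty,1)\times(-\infty,1)\\
B_6&\cL&(-\infty,1)\times\R\times(-1,0)\\
B_7&\cL&(0,2)\times(0,\infty)\times(-\infty,0)\\
B_8&\cL&(0,2)\times(-\infty,0)\times(-1,0)\\
B_9&\cL&(-\infty,2)\times(-1,1)\times(-1,0)
\end{array}
\]
Each of the two product discs of $B_3$ joins the two boundary tori, and each torus contains one ascending and one descending end of a disc.
\item The Seifert multislope $(r+1,s-1,-1)$ on $\cL'$ gives the surgery on $L(-2,-2,-2)$ with Seifert slopes $(r,s)$. The Seifert multislope $(r-n+2,s-n,-\frac1n)$ on $\cL$ gives the $(r,s)$-surgery on $L_n$ in the canonical framing. Its canonical coefficients on $\cL$ are $(r-n,s-n,-\frac1n)$.
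\end{enumerate}
\end{thm}

Up to mirroring, $\cL$ is the Montesinos link with tangles $\frac12,-\frac12,\frac32$, that is, the pretzel link $P(2,2,2)$. Every permutation of its components is induced by an isotopy. Writing $L_n(r,s)$ for the surgery in the canonical framing, we obtain
\begin{equation}\label{swap}
L_n\bigl(n-\tfrac1q,\;n+t\bigr)\cong L_q\bigl(q-\tfrac1n,\;q+t\bigr).
\end{equation}

We also use three general results.
\begin{itemize}
\item A laminar branched surface fully carries an essential lamination and has no disc of contact \cite{Li1}.
\item A closed orientable hyperbolic $3$-manifold with $b_1>0$ has a smooth co-orientable taut foliation \cite[Theorem 5.5]{Gab}.
\item Every compactly supported $C^\infty$ diffeomorphism of an open interval is a product of two commutators of such diffeomorphisms \cite{BIP,Tsu}.
\end{itemize}

\section{Smooth taut foliations}\label{sec:smooth}

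Throughout this section $\F$ is a co-oriented $C^0$ foliation of a closed oriented $3$-manifold $M$. We deduce Theorem \ref{smooth} from the following statement.

\begin{thm}\label{general}
Suppose that $\F$ has no invariant transverse measure and that each minimal set contains a leaf with non-cyclic fundamental group. Then $M$ supports a smooth co-oriented taut foliation.
\end{thm}

\subsection{Systems and defects}

Take a triangulation of $M$ such that, on each tetrahedron, $\F$ is homeomorphic to the foliation by level sets of a linear function with distinct values at the vertices. Arbitrarily fine such triangulations exist, by leafwise smoothing \cite{Cal} and jiggling \cite{Th1}. The vertices of each simplex are ordered, and we parametrise each edge by $[0,1]$.

A \emph{system} assigns to each triangle $t$ an increasing homeomorphism $\gamma_t\colon[0,1]\to[0,2]$, from its long edge to the concatenation of its two short edges. The \emph{defect} of a tetrahedron $\Delta=0123$ is the following homeomorphism of its long edge:
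\[
\delta_\Delta=\bigl((\gamma_{012}\sqcup\id)\,\gamma_{023}\bigr)^{-1}(\id\sqcup\gamma_{123})\,\gamma_{013}.
\]
A system is \emph{flat} if all its defects are trivial. It is \emph{smooth} if each $\gamma_t$ is a $C^\infty$ diffeomorphism and is a translation near each endpoint. The foliation $\F$ defines a flat system.

Conversely, a flat system defines a co-oriented foliation of $M$. The dual spine of the triangulation is a branched surface, with one sector $\sigma_e$ for each edge $e$ and one complementary ball for each vertex. Glue the horizontally foliated boxes $\sigma_e\times[0,1]$ along the branch arcs by the maps $\id\times\gamma_t$. Flatness says that the gluings agree over the triple points. Then collapse each complementary ball by identifying its upper and lower discs. If the system is smooth, all the coordinate changes are smooth, including those across the identified discs. The smooth structure of $M$ is unique, so we then get a $C^\infty$ foliation of $M$.

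For a face $t$ of $\Delta$, embed the long edge of $t$ in that of $\Delta$ by a map $j_{t,\Delta}$. This is the identity for $t=013$ and $t=023$, the restriction of $\gamma_{023}^{-1}$ for $t=012$, and the restriction of $\gamma_{013}^{-1}$ for $t=123$.

The \emph{graph} of a system has nodes $(\Delta,s)$ with $0<s<1$. For each common face $t$ of $\Delta$ and $\Delta'$ and each $0<s<1$, an edge joins $(\Delta,j_{t,\Delta}s)$ to $(\Delta',j_{t,\Delta'}s)$. A path has a holonomy, composed of the maps $j^{\pm1}$, which depends continuously on the system. For a flat system the nodes are the normal discs and the components are the leaves.

Suppose that each $\gamma_t$ is replaced by $\gamma_t\varphi_t$. Let $\bar\varphi_t=j_{t,\Delta}\varphi_tj_{t,\Delta}^{-1}$, extended by the identity. The new defect of $\Delta$ is
\begin{equation}\label{gauge}
(\bar\varphi_{012}\,\bar\varphi_{023})^{-1}\;\delta_\Delta\;(\bar\varphi_{123}\,\bar\varphi_{013}).
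\end{equation}
Thus a factor $\psi$ of $\delta_\Delta$ supported in the image of $j_{t,\Delta}$ can be cancelled by changing $\gamma_t$. This multiplies the defect on the other side of $t$ by a conjugate of $\psi^{\pm1}$. (A factor is first brought to the required end of the product by conjugating it by the other factors.) By repeating this step we \emph{move} $\psi$ along a path of the graph. The intermediate defects return to their previous values.

A \emph{block} is an embedded product $\Sigma\times[0,1]$, foliated by its levels, where $\Sigma$ is a compact connected surface of genus at least two.

\begin{lemma}\label{blocks}
Suppose that there are finitely many disjoint blocks, and that each leaf of $\F$ meets one of them in a dense set of levels. Then $M$ supports a smooth co-oriented taut foliation.
\end{lemma}

\begin{proof}
Take a fine triangulation. In a generic level of each block, choose a finite connected subgraph $G$ whose normal discs form a surface of genus at least two. Choose also a path, in another leaf, joining two nodes of one tetrahedron that lie on opposite sides of a node of $G$. Call it the \emph{return path}.

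Replace each block by a thin family of parallel copies $G_u$, $u\in[0,1]$, of $G$. We take these families disjoint from the return paths, with $G_0$ and $G_1$ in leaves that miss the vertices. Every leaf still meets the interior of a block.

Every node is joined to the interior of a block by a path, and the same sequence of triangles serves for nearby nodes. Nodes near an end of $[0,1]$ can first be led around the corresponding vertex, into a tetrahedron where that vertex is not extreme. By compactness, these paths can be chosen of bounded length.

Let $P$ be the finite set consisting of the nodes of all the $G_0$ and $G_1$, together with those of the finite components of their complement. Each component of the complement of $P$ contains nodes arbitrarily far from $P$. Hence every node outside $P$ reaches the interior of a block by a path that avoids $P$. Every node of $P$ does so by a path that leaves $P$ and does not return. Cover the long edges by finitely many intervals, each carried into the interior of a block along one such path. Take them so short that their images meet $P$ only where the chosen path does.

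Approximate the system of $\F$ by a smooth system. At the finitely many points corresponding to sides of discs of $P$, we require each $\gamma_t$ to keep its value and to be a translation nearby. The defects are then smooth, $C^0$-small, and trivial near $P$ and near the endpoints. Write each defect as a product of $C^0$-small diffeomorphisms that are trivial near $P$ and are supported in the intervals of the cover. Move these factors, one at a time, along the chosen paths.

The number of steps was fixed before the approximation was chosen. So if the approximation is close enough, all the systems that occur stay close to the original one and all the moves are possible. No move changes the germs at the sides of $P$. We end with a smooth system whose defects are supported in the interiors of the blocks.

Consider one block, and let $\Sigma'$ be the surface obtained by gluing the discs of $G$ along the edges of $G$. Over each vertex of $\Sigma'$ lies an interval, running from $G_0$ to $G_1$. Identify it with $[0,1]$ by a diffeomorphism that is a translation near each end. Each side of each disc now carries an element of $\mathcal D=\mathrm{Diff}^\infty_c((0,1))$, and the defect of a disc is the product around its boundary.

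The elements on interior sides can be changed freely without affecting defects outside the block. All the defects in the block can therefore be made trivial, provided there is a homomorphism $\pi_1(\Sigma')\to\mathcal D$ with the prescribed conjugacy classes on $\partial\Sigma'$. One exists because $\Sigma'$ has genus at least two and each element of $\mathcal D$ is a product of two commutators.

We have obtained a smooth flat system, which is $C^0$-close to the original one outside the blocks. Each of its leaves meets a block. The return paths persist, and by tilting them we get closed transversals that cross the blocks. So the foliation is taut.
\end{proof}

\subsection{Wandering intervals}

From now on $\F$ has no invariant transverse measure, so it has no compact leaves. The next lemma is a version of Sacksteder's theorem for $C^0$ foliations; compare \cite{DKN,Bow}.

\begin{lemma}\label{contraction}
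Let $Z$ be a minimal set. There are a simple cycle in the graph, based at a node $x_0\in Z$, and a nearby point $t\in Z\setminus\{x_0\}$, such that the iterates $g^n(t)$ under the holonomy $g$ of the cycle converge to $x_0$.
\end{lemma}

\begin{proof}
Let $U$ be an open transverse interval meeting $Z$, and let $I$ be a compact transverse interval. Denote by $N_U(I)$ the supremum of the number of disjoint holonomy images of $U$ in $I$. This function of $I$ is invariant under holonomy, and additive up to an error of one. Fix an interval $I_0$ whose interior meets $Z$. By minimality $N_U(I)\le C_I(N_U(I_0)+1)$ with $C_I$ independent of $U$, and $N_U(I_0)\to\infty$ as $U$ shrinks to a point of $Z$.

Suppose that all these numbers are finite. Then an ultralimit of $N_U(I)/N_U(I_0)$ is additive and invariant. It is small on short intervals, because a small neighbourhood of a point of $Z$ has many disjoint images in $I_0$. It is therefore an invariant transverse measure, a contradiction.

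So some $U$ has arbitrarily short images accumulating at a point of $Z$. By minimality, some holonomy map sends $U$ into a compact subinterval of $U$ that omits a point of $Z\cap U$. The orbit of that point converges to a fixed point in $Z$. Thus the holonomy germ of some closed path is non-trivial on $Z$.

This germ is a product of conjugates of germs of simple cycles. So some simple cycle has a holonomy $g$ that moves points $t\in Z$ arbitrarily close to its base. After replacing $g$ by $g^{-1}$ if needed, $g^n(t)$ converges to a fixed point $x_0\in Z$ between $t$ and the base. The cycle through $x_0$ is still simple.
\end{proof}

Every leaf passing between $x_0$ and $t$ accumulates on $Z$. By compactness, finitely many such open intervals meet all the leaves. Hence there are only finitely many minimal sets.

\begin{lemma}\label{rays}
Let $\ell$ be a leaf of a minimal set $Z$. There are an open interval $J$ meeting $Z$ and an infinite path, with holonomy defined on all of $J$, such that the successive images of $J$ are pairwise disjoint and accumulate only at points outside $\ell$.
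\end{lemma}

\begin{proof}
Let $c$ be the cycle of Lemma \ref{contraction}, and say that $t>x_0$. Let $A$ be the union of the images of $[x_0,t]$ at the nodes of $c$. We may assume that these images are disjoint. The leaf of $x_0$ is dense in $Z$, so there is a path from $c$ to $A\setminus c$. Take a shortest one, and change the base of $c$ so that it starts at $x_0$. Continue it for ever along the spiral in $A$ that converges to $c$.

Let $W$ be a short closed interval around $x_0$. Its successive images along this path are pairwise disjoint and converge to $c$. We choose the upper endpoint of $W$ outside all of them. Let $k_1,k_2\colon W\to W$ be the holonomies at the first and at the second return to $W$. Their images are disjoint and miss a neighbourhood $J\subset W$ of $x_0$.

A sequence $\omega\in\{1,2\}^{\mathbb N}$ defines an infinite path, by concatenating the paths of $k_{\omega_1},k_{\omega_2},\dots$. The intervals $J_n=k_{\omega_n}\cdots k_{\omega_1}(J)$ are pairwise disjoint by the ping-pong argument. Hence so are all the intermediate images.

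An accumulation point of the $J_n$ determines an infinite backward itinerary, all of whose finite subwords occur in $\omega$. Let $\omega$ range over Sturmian sequences of distinct slopes. Any two of these have only finitely many subwords in common, so we get uncountably many disjoint accumulation sets in $W$. One of them misses the countable set $\ell\cap W$. The intermediate images accumulate on the same leaves as the $J_n$.
\end{proof}

\subsection{Creating genus}

\begin{proof}[Proof of Theorem \ref{general}]
Let $Z$ be a minimal set and $\ell\subset Z$ a non-cyclic leaf. The set $Z$ accumulates on $\ell$ from at least one side, say the positive side. Choose a compact connected subsurface $\Sigma\subset\ell$ with $\chi(\Sigma)<0$ and with no compact complementary components. Choose two disjoint properly embedded arcs in $\Sigma$ with connected complement. Let $a\vee b$ be a dual wedge of simple loops, each crossing one arc once and missing the other.

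In the setting of Lemma \ref{rays}, each point of $\ell\cap J$ starts a proper ray in $\ell$. These rays are disjoint, so all but finitely many miss $\Sigma$. By minimality each component of $\ell\setminus\Sigma$ meets $J$ infinitely often. We can therefore extend the two arcs, outside $\Sigma$, to two disjoint proper lines that end in four of these rays.

Take a short positive transversal $[0,\varepsilon]$ at the wedge point, and write $a,b$ also for the holonomies of the two loops. Orient the loops so that $a(\varepsilon)\le\varepsilon$ and $b(\varepsilon)\le\varepsilon$. Transport $[0,\varepsilon]$ along each loop as far as its crossing point, and then along the whole of the line that it crosses. This produces two transverse strips $\R\times[0,\varepsilon]$.

The ends of the strips accumulate away from $\ell$. So for small $\varepsilon$ the strips are embedded and disjoint, and they meet a neighbourhood of $\Sigma$ only over the two arcs. They also lie as close to $Z$ as we wish.

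Cut $\F$ along each strip and reglue it by a homeomorphism of $[0,\varepsilon]$. In terms of systems, we insert a conjugate of this homeomorphism, or of its inverse, wherever the line crosses a triangle. All but finitely many insertions have disjoint supports, so the new $\gamma_t$ are homeomorphisms. The lines are simple and disjoint, so the factors in \eqref{gauge} cancel in pairs and the new system is flat.

In this way $a$ and $b$ can be replaced by \emph{arbitrary} increasing homeomorphisms from $[0,\varepsilon]$ onto $[0,a(\varepsilon)]$ and $[0,b(\varepsilon)]$. A new leaf that reaches the interior of a strip, from either side, can follow it back to $\Sigma$ and so meets $(0,\varepsilon)$.

Choose $a$ with $a(s)<s$ on $(0,\varepsilon)$, and choose a closed fundamental domain $I\subset(0,b(\varepsilon))$ for it. In the interior of $I$ take ten disjoint closed intervals $U_1,\dots,U_5,V_1,\dots,V_5$, each parametrised by $[0,1]$. Number the pairs $(i,j)$ by $m=1,\dots,25$, and let $O_1,O_2,\dots$ be a basis of open subintervals of $U_1$. We require that
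\begin{itemize}
\item $b$ maps $a^m(U_i)$ onto $a^m(V_j)$, preserving the parameter, where $(i,j)$ is the $m$-th pair;
\item $b$ maps $a^{26+2m}(I)$ into $a^{26+2m}(O_m)$ for every $m\ge1$.
\end{itemize}
These conditions respect the order, so some homeomorphism $b$ satisfies them.

For each value of the parameter, the new foliation contains a graph lying over $a\vee b$. It consists of ten paths along $a$ and twenty-five edges along $b$, and it has $K_{5,5}$ as a minor. By Euler's formula, its regular neighbourhood in the leaf has genus at least three. These neighbourhoods form a block. By the second condition, every leaf that meets $(0,\varepsilon)$ meets this block in a dense set of levels.

Do this near each of the finitely many minimal sets. A new leaf that missed the interiors of all the strips would be a leaf of $\F$. It would then accumulate on a minimal set, and hence meet the interior of a strip. So there is no such leaf, and Lemma \ref{blocks} applies.
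\end{proof}

\begin{proof}[Proof of Theorem \ref{smooth}]
By Gabai's theorem we may assume that $b_1(M)=0$. An invariant transverse measure would give a class in $H^1(M;\R)$ that is positive on a closed transversal, so there is none.

Suppose that all the leaves of some minimal set $Z$ are planes or annuli. Let $C$ be the completion of the component of $M\setminus Z$ that contains the non-cyclic leaf. It is irreducible and $\pi_1$-injective, and it is the union of a compact manifold $N$ and $I$-bundles over non-compact surfaces \cite{GO}.

The boundary of $C$ consists of finitely many planes and annuli. After enlarging $N$, we may therefore assume that the bases of the $I$-bundles are copies of $S^1\times[0,\infty)$. Then $\pi_1(C)=\pi_1(N)$, and $\partial N$ consists of spheres and tori. Since $\pi_1(M)$ contains no $\mathbb Z^2$, the manifold $N$ is a ball or a solid torus. This is impossible, because the leaves of a taut foliation are $\pi_1$-injective. So Theorem \ref{general} applies.
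\end{proof}

\section{Leaves with non-cyclic fundamental group}\label{sec:leaves}

In this section $M$ is a closed orientable hyperbolic manifold with \emph{no} smooth co-orientable taut foliation. In particular it is a rational homology sphere.

\subsection{The index of a sector}

Call a co-oriented branched surface in $M$ \emph{admissible} if it has no sink discs, carries no closed surface, and has exterior a product $R\times I$ with vertical boundary $\partial R\times I$, where $R$ has no disc components.

The \emph{index} of a sector $\sigma$ is $\ind\sigma=\chi(\sigma)-o(\sigma)$. Here $o(\sigma)$ is the number of maximal outward arcs in $\partial\sigma$, where entire boundary circles are not counted. This is the index in $\sigma$ of the maw vector field; see \cite{Mos}.

\begin{lemma}\label{index}
If $B\subset M$ is admissible, then $\chi(R)=0$ and every sector has index zero.
\end{lemma}

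\begin{proof}
An admissible branched surface is laminar. The lamination that it fully carries extends over the product regions to a co-oriented foliation. This foliation has no compact leaves, so it is taut. Since there are no discs of contact, each component of $R$ is $\pi_1$-injective in a leaf. Theorem \ref{smooth} now gives $\chi(R)=0$.

Suppose that $\ind\sigma<0$. We split $B$ to an admissible branched surface with $\chi(R)<0$, which contradicts the first paragraph.

If $\chi(\sigma)<0$, split along a slightly smaller copy of $\sigma$. This adds a copy of $\sigma$ to $R$ and creates no disc sectors.

Otherwise $\sigma$ is a disc with $o(\sigma)\ge2$ or an annulus with $o(\sigma)\ge1$. Choose an arc in $\sigma$, with endpoints on inward sides, that cuts off a disc containing exactly one outward arc. Split along a thin band around this arc, joining the two cusps at its ends. This adds a $1$-handle to $R$. Each of the two parts of $\sigma$ has an outward side or is not a disc. The two sheets of the band merge with the sectors behind the cusps, and the long sides of the band are outward sides of the merged sectors. So no sink disc is created.

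Thus all the indices are non-negative. At a triple point, exactly two of the six corners separate an inward side from an outward side. So the sum of the indices is $\sum\chi(\sigma)$ minus the number of triple points. This equals $\chi(B)=\chi(R)=0$.
\end{proof}

\subsection{Fillings of fibered branched surfaces}

\begin{prop}\label{criterion}
Let $B\subset X$ be a fibered branched surface with $d$ product discs, realising all rational multislopes in an open box $\prod I_i$. Suppose that $M$ is the filling along a multislope $(p_i/q_i)$ in this box. Fix positive weights on each $\tau_i$ with class $p_i\mu+q_i\lambda$. Then:
\begin{itemize}
\item[(a)] $d=-\chi(S)$;
\item[(b)] there are integers $x_i,y_i$ such that $x_iq_i-y_ip_i=1$, $x_i-y_it>0$ for all $t\in I_i$, and $\sum x_i\ge d$;
\item[(c)] no $I_i$ is equal to $\R$;
\item[(d)] no product disc has weight greater than $1$ at both ends.
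\end{itemize}
\end{prop}

\begin{proof}
The weighted rectangles of $\tau_i$ make up the torus $T_i$, foliated by circles of slope $p_i/q_i$ and slit along one leaf segment for each bigon. The circles are parametrised by the core $\R/\mathbb Z$ of the filling solid torus. The levels of the slits cut the core into intervals, which we call \emph{layers}. The cross-section of a branch of $\tau_i$ is a concatenation of layers. We call the branch \emph{simple} if its cross-section is a single layer.

As in \cite{Li2}, attach to $B$ one meridian disc for each layer, and call the result $\widehat B$. Along a simple branch, the meridian disc continues into a sector of $B$. Along any other branch several sheets merge, with cusp direction pointing into $X$. There we push the branch curves apart to make $\widehat B$ generic. Each thin sector so created has an outward side, the one facing $X$.

Every other sector of $\widehat B$ is a union of sectors of $B$ and meridian discs, glued along arcs. If it is a disc, then either it contains a disc sector of $B$, or it is a single meridian disc. In both cases it has an outward side.

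A closed surface carried by $\widehat B$ has zero intersection number with the cores. So it uses no meridian disc, hence no product disc, and it would lie in $S$. Thus there is no such surface.

The exterior of $\widehat B$ is $R\times I$, where $R$ is obtained from $S\setminus\bigcup\alpha_i$ by attaching one disc for each level, along the slits at that level. So $\widehat B$ is admissible, and
\[
\chi(R)=\bigl(\chi(S)+d\bigr)-\bigl(2d-\#\{\text{layers}\}\bigr).
\]
By Lemma \ref{index} both brackets vanish. This proves (a), and shows that there are $2d$ layers and that each level contains just one slit.

A product disc with no simple end is a sector of index $-1$. This proves (d).

Now form a graph whose vertices are the layers. A product disc with two simple ends gives an edge, and one with a single simple end gives a half-edge. There are $2d$ vertices and $d$ discs, so at least $d$ components are trees without half-edges.

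Suppose that no layer of such a tree is the cross-section of a branch in $\partial S$. Then its meridian discs and product discs form a disc sector whose whole boundary is outward. This sector has index $1$, contradicting Lemma \ref{index}. Hence every layer is the cross-section of some branch, and for at least $d$ layers the branch can be taken in $\partial S$.

Choose such a branch for each layer, in $\partial S$ whenever possible. Join the cross-sections of consecutive layers through the bigon at their common level. We get a closed curve $c_i=x_i\mu+y_i\lambda$ on $T_i$ that visits every bigon and always crosses $\tau_i$ positively. It meets the filling slope once, it meets every realised slope positively, and it meets $\partial S$ in $x_i$ points. This proves (b).

Finally, suppose that $I_i=\R$. The cone of classes carried by $\tau_i$ is closed, so it contains $\mu$ and $-\mu$. Hence there is a non-zero, non-negative weight system with trivial class. It is the boundary of a combination of bigons, whose coefficients vary monotonically along $c_i$. They are therefore all equal, and the weight system is zero. This contradiction proves (c).
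\end{proof}

In (b), the fraction $x_i/y_i$ is a Farey neighbour of $p_i/q_i$ lying outside $I_i$. Omitting the index $i$, we record the consequences.
\begin{itemize}
\item[(F1)] If $I=(-\infty,e)$ with $e\in\mathbb Z$, then $p/q$ is an integer or equals $e-\frac1q$. If $I=(e,\infty)$, it is an integer or equals $e+\frac1q$.
\item[(F2)] If $I=(-\infty,1)$, then $x=1$. If $I=(-\infty,0)$ or $(0,\infty)$, then $x\le1$, with equality only if $p/q$ is an integer.
\item[(F3)] If $I=(-1,0)$, then $x\le1$, with equality only if $p/q=-1+\frac1q$.
\item[(F4)] If $I=(0,2)$ and $p/q\ge1$, then $p/q=2-\frac1q$ and $x\le2$.
\end{itemize}

We now prove Theorem \ref{main}. An $L$-space has no co-orientable taut foliation. So let $M$ be a non-$L$-space surgery on $L$, still hyperbolic and without a smooth co-orientable taut foliation. We must show that one of (E1)--(E3) holds. By Theorem \ref{santoro}(1) and Proposition \ref{criterion}(a), up to mirroring $L$ is $L_n$ or $L(-2,-2,-2)$.

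\subsection{Study of the links $L_n$ for $n\ge2$}\label{Ln}

We may assume that $r\le s$, so that $r<n$. If $r<n-1$, then $B_6$ contradicts Proposition \ref{criterion}(c). Hence $n-1\le r<n$.

If $s>n$, we use $B_7$. By (F4) we have $r=n-\frac1q$ and $x_1\le2$, and by (F2) we have $x_3\le0$. Since $\sum x_i\ge3$, it follows that $x_2=1$ and that $s$ is an integer. This is (E2).

If $s=n$, then $B_9$ and (F1) give (E2) again.

If $s<n$, we use $B_8$. The surgery $L_n(n-1,n-1)$ has $b_1>0$, so $s$ is not an integer. By (F1) and (F4) we have $r=n-\frac1q$ and $s=n-\frac1{q'}$, with $q\le q'$ and $q'\ge2$. Since $x_1\le2$ and $x_2\le0$, we need $x_3=1$, and then (F3) forces $n=2$.

By \eqref{swap}, $M$ is also $L_{q'}(q'-\frac12,q'-\frac1q)$, and the same argument forces $q'=2$. So $M$ is $L_2(\frac32,\frac32)$ or $L_2(1,\frac32)\cong L_1(\frac12,\frac12)$. This is (E3).

\subsection{Study of the Whitehead link}

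Again we assume that $r\le s$ and $r<1$. Both coefficients are non-zero, since $b_1(M)=0$.

If $s<0$, then $B_1$ and (F1) give (E1). If $r<0<s$, then $B_2$ and (F2) give (E1), because $x_1+x_2\ge2$.

Suppose that $0<r<1$. Then $s\ne1$, since surgeries on the trefoil are not hyperbolic. Using $B_1$ when $s<1$ and $B_7$ when $s>1$, we find $r=1-\frac1q$ with $q\ge2$. By \eqref{swap}, $M\cong L_q(q-1,s+q-1)$. Section \ref{Ln} now shows that $s$ is a positive integer, which is (E2), or that (E3) holds.

\subsection{Study of the link $L(-2,-2,-2)$}

Here $(r,s)$ denotes the Seifert multislope, which differs from the canonical one by integers. Suppose that $r$ is not an integer.

Let $r>0$. If $s>-1$, then $B_3$ contradicts (F1). If $s\le-1$, exchange the components and use the multislope $(s+1,r-1,-1)$ on $\cL'$. When $r<1$, the branched surface $B_5$ contradicts (F1). When $r>1$, the branched surface $B_4$ and (F2) give $\sum x_i\le2$, again a contradiction.

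Let $r<0$. If $s<1$, then $B_1$ contradicts (F1), so $s\ge1$. By (F1) for $B_4$ or $B_5$, we have $r=-\frac1q$. By (F1) for $B_3$, we then have $r=-\frac12$ and $s$ is an integer.

Now consider weights on $\partial B_3$. On the first torus the weight of the descending end exceeds that of the ascending end by $1$. On the second torus the weight of the ascending end exceeds that of the descending end by $s\ge1$. The two heavier ends belong to the same product disc, which contradicts Proposition \ref{criterion}(d).

So $r$ is an integer, and by symmetry so is $s$. This is (E1), and Theorem \ref{main} is proved. \qed

\section{Surgeries without $C^2$ taut foliations}\label{sec:rigid}

We now prove Theorem \ref{rigid}. We first study the action on the leaf space, in the manner of Roberts--Shareshian--Stein \cite{RSS} and Fenley \cite{Fen}. We then show that a $C^2$ action must be projective near one leaf. This is the phenomenon behind Ghys's rigidity theorem \cite{Ghy}, and our argument for it follows the renormalisation theory of Khanin and Vul \cite{KV}.

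Put $b=m\ge5$ and $c=-n\ge1$. By the standard presentation for the two-bridge link with fraction $8/5$ \cite{BZ}, the fundamental group $\Gamma$ of the surgery is generated by meridians $y,z$ satisfying
\begin{equation}\label{rel1}
z^{c+1}=y^{-1}zyz^{-1}yzy^{-1},\qquad y^{1-b}=z^{-1}yzy^{-1}zyz^{-1}.
\end{equation}
The signs are fixed by the fact that $+1$-surgery on one component yields the trefoil. With $x=z^{-1}y^{-1}zy$, these relations read
\begin{equation}\label{rel2}
xyx^{-1}=z^cy,\qquad x^{-1}zx=y^{-b}z.
\end{equation}
Substituting \eqref{rel1} into both sides, one checks that
\begin{equation}\label{rel3}
y\,z^{c+2}\,y=z\,y^{2-b}\,z.
\end{equation}

Call a generating pair of $\Gamma$ \emph{standard} if it satisfies \eqref{rel1}. If $(y,z)$ is standard, so are the following pairs.
\begin{itemize}
\item The pair $(y^{-1},z^{-1})$, because the words in \eqref{rel1} are palindromes.
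\item The pair $(u,z^{-1})$, where $u=z^cy$. Its commutator is $x'=zx^{-1}z^{-1}$, and \eqref{rel2} gives $x'ux'^{-1}=z^{-c}u$ and $x'^{-1}z^{-1}x'=u^{-b}z^{-1}$.
\item The pair $(y,z^{-1}y^b)$, which is conjugate to the previous one by $x$.
\end{itemize}

\subsection{A fixed leaf}

Let $\F$ be a co-oriented taut foliation of the surgered manifold. The leaf space of its lift to the universal cover is a simply connected oriented $1$-manifold, possibly non-Hausdorff. It is partially ordered by positive transversals, and the leaves between two comparable leaves form an interval.

A \emph{cataclysm} is the set of limits of a monotone sequence, when there is more than one. For each cataclysm, add a vertex to serve as the limit, and join it by an arc to each of its leaves. This gives a real tree $T$, in which each arc is a finite union of monotone arcs meeting at \emph{cusps}. By tautness, every leaf is moved to a higher leaf by some element of $\Gamma$. Since the leaves of a cataclysm are incomparable, $\Gamma$ fixes no point of $T$.

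A \emph{direction} at $p$ is a component of $T\setminus\{p\}$. For $g\in\Gamma$ put $C(g)=\{p\in T: p\in[g^{-1}p,gp]\}$. We use the following elementary facts; compare \cite{Fen}.
\begin{itemize}
\item The set $C(g)$ is a non-empty subtree, and it meets each arc in a closed set.
\item A non-fixed point $p\in C(g)$ lies on the \emph{local axis} $\bigcup_j g^j[p,gp]$, a line that $g$ translates. A subtree of $C(g)$ without fixed points lies in a single local axis.
\item Let $P$ be a direction at $r\in C(g)$ that misses $C(g)$. Then $gP\cap P=\emptyset$. If $g^jP$ meets $P$ for some $j\ne0$, then $gr=r$ and $g^jP=P$.
\end{itemize}

\begin{lemma}\label{fixed}
Let $(y,z)$ be a standard pair.
\begin{enumerate}
\item The element $z$ fixes no point of $C(y)$.
\item If $y$ fixes a point of $C(z)$, then it fixes a leaf $p$ such that $zp$ is comparable with $p$ and different from it.
\end{enumerate}
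\end{lemma}

\begin{proof}
Let $N(p,q)$ be the least number of monotone arcs that cover $[p,q]$. This is an invariant metric. Suppose that $p\in C(g)$ is not fixed, and that $N(p,g^jp)\le2N(p,gp)$ for some $j\ge3$. We claim that the local axis through $p$ is monotone. Say that it has $\nu$ cusps in $(p,gp)$ and $e\in\{0,1\}$ cusps at $p$. Then $\nu+e$ is even, since $g$ preserves the orientation, and $3\nu+2e+1\le2\nu+2$. So $\nu=e=0$.

(1) Suppose that $zp=p\in C(y)$. Then $yp\ne p$. By \eqref{rel3} we have $y^{b-2}=zy^{-1}z^{-c-2}y^{-1}z$, so the claim applies to $y$. But then the two sides of this relation move $p$ in opposite directions.

(2) Suppose that $yp=p\in C(z)$. We have $z^{c+2}=y^{-1}zy^{2-b}zy^{-1}$, so the claim applies to $z$. If, say, $zp>p$, the relation gives
\begin{equation}\label{between}
p<y^{-1}zp<z^{c+2}p .
\end{equation}
So $y$ preserves the upper direction of the local axis at $p$. By the inverse relation it also preserves the lower one. Hence $y$ fixes a leaf on the axis: either $p$ itself, or the leaf at the end of the added arc through $p$.
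\end{proof}

\begin{lemma}\label{leaf}
For some standard pair, $y$ fixes a point of $C(z)$.
\end{lemma}

\begin{proof}
Suppose not. Then for every standard pair, the set $J=C(y)\cap C(z)$ contains no fixed point of $y$ or of $z$. Write $u=z^cy$.

Assume first that $J$ is empty. Let $[p,r]$ be the bridge from $C(y)$ to $C(z)$. Let $Q$ be the direction at $p$ containing $r$, and $P$ the direction at $r$ containing $p$. Then $y^{\pm1}Q\subset P$ and $z^{\pm1}P\subset Q$. So \eqref{rel1} gives $z^{c+1}Q\subset P$. Since $P$ meets $Q$, we get $zr=r$ and $z^{c+1}P=P$. Therefore $ur\in z^{-1}P$ and $u^{-1}r\in P$, so $r\in C(u)$. This contradicts Lemma \ref{fixed}(1) for the pair $(u,z^{-1})$.

So $J$ is a point or an interval, contained in a local axis of $y$ and in one of $z$. If these elements translate $J$ in opposite directions, replace the pair by $(y,z^{-1}y^b)$. We may thus assume that they both translate it forwards, or that it is a point.

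If $J$ has no backward endpoint, it contains the backward end of both local axes. For $q\in J$ far enough back, the point $z^{c+2}q=y^{-1}zy^{2-b}zy^{-1}q$ then lies behind $z^2q$, which is absurd.

So let $q$ be the backward endpoint of $J$, and write $D(g)$ for the direction at $q$ that contains $gq$. Then $D(y^{-1})\ne D(z^{-1})$, and both of these differ from $D(y)$ and $D(z)$. Hence, for any positive word $w$ in $y$ and $z$, we have $q\in C(w)$. Moreover $D(w)$ is determined by the first letter of $w$, and $D(w^{-1})$ by the last.

Apply this to $xyx^{-1}=z^cy$ and to $xzx^{-1}=(z^cy)^bz$. We see that $xJ$ is a non-degenerate interval with backward endpoint $q$. Thus $xq=q$, and $xD(y^{-1})=D(u^{-1})=D(y^{-1})$. But $x$ sends $y^{-1}z^{-1}q\in D(y^{-1})$ to $z^{-1}y^{-1}q\in D(z^{-1})$, a contradiction.
\end{proof}

\subsection{Renormalisation}

\begin{proof}[Proof of Theorem \ref{rigid}]
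Suppose that $\F$ is of class $C^2$. Write $0$ for the leaf given by Lemmas \ref{fixed} and \ref{leaf}. Put $h=x$ and $k=z^{-1}$. The definition of $x$ and the relations \eqref{rel2} are together equivalent to
\begin{equation}\label{rel4}
yhy^{-1}=k^ch,\qquad yky^{-1}=k^chk,\qquad h^{-1}k^{-1}hk=y^{-b}.
\end{equation}
In particular $hk0=kh0$.

By \eqref{between}, the leaves $z0$ and $y^{-1}z0$ are comparable. So $h0$ is comparable with $0$, and by the first relation it differs from $0$. The equality $hk0=kh0$ can be rewritten as $zyz^{-1}y^{-1}0=yh0$. The element on the left is the commutator of the standard pair $(y^{-1},z^{-1})$. Passing to that pair and reversing the co-orientation if necessary, we may assume that $k0<0<h0$.

\emph{Step 1: a circle map.} Let $I=[k0,h0]$. Define $f=h$ on $[k0,0]$ and $f=k$ on $[0,h0]$. Once the ends of $I$ are identified, $f$ is a piecewise $C^2$ circle homeomorphism.

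The sequence $k^jh0$ is decreasing, with $k^ch0=yh0>0$ and $k^{c+1}h0=yk0<0$. Hence, by \eqref{rel4}, the first return map of $f$ to $yI$ is $yfy^{-1}$. The first return map to $I_j=y^jI$ therefore has branches $h_j=y^jhy^{-j}$ and $k_j=y^jky^{-j}$. Since this renormalisation never stops, the rotation number of $f$ is irrational.

By Denjoy's theorem and Denjoy's inequality for piecewise $C^2$ maps \cite[Chapter VI]{Her}, $f$ is minimal and the derivatives of these return maps are bounded below by some $\eta>0$. Consequently
\[
h_j0-h_{j+1}0\ge\bigl|h_j[k_j0,0]\bigr|\ge\eta\,|k_j0|,\qquad k_{j+1}0-k_j0=\bigl|k_j[0,h_{j+1}0]\bigr|\ge\eta\,h_{j+1}0 .
\]
Adding these gives $|I_j|\ge(1+\eta)|I_{j+1}|$. So $\rho=y'(0)$ is less than $1$, and $\rho^{-j}y^j$ converges in $C^1$ on $I$ to a coordinate in which $y$ is linear.

\emph{Step 2: the branches are M\"obius maps in this coordinate.} For a diffeomorphism $g$ put
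\[
E_g(s,t)=\log\frac{g'(s)\,g'(t)\,(s-t)^2}{(g(s)-g(t))^2}.
\]
This is a cocycle under composition, and it vanishes identically exactly when $g$ is a M\"obius map. If $g$ is $C^2$, then $E_g(s,t)=o(|s-t|)$ uniformly.

The iterates of $[k_j0,0]$ under $f$, before they return to $I_j$, have disjoint interiors. By minimality their maximal length tends to zero. Hence $E_{h_j}\to0$ uniformly on $[k_j0,0]$, and similarly for $k_j$. Conjugating by $\rho^{-j}$ and passing to the limit proves the assertion.

\emph{Step 3: a trace identity.} Represent the two branches by $H,K\in SL_2(\R)$, with denominators positive on their domains. Represent $y$ by $Y=\mathrm{diag}(\mu,\mu^{-1})$, where $\mu=\sqrt\rho$. The first two relations of \eqref{rel4} describe the first return map, so they hold for these matrices, signs included.

They imply that $H^{-1}K^{-1}HK$ commutes with $Y$, so this matrix is diagonal. Comparing the denominators and the derivatives of $hk$ and $kh$ at $0$, we see that it equals $Y^{-b}$. Thus $Y$ and $Z=K^{-1}$ satisfy \eqref{rel3}, that is,
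\[
Z^{-1}YZ^{c+2}=Y^{2-b}ZY^{-1}.
\]

We have $Z_{12}\ne0$ because $k0\ne0$. We also have $Z_{21}\ne0$, since otherwise all the matrices would be triangular and the commutator $Y^{-b}$ would be unipotent. Put $\beta(A)=A_{12}/Z_{12}-A_{21}/Z_{21}$ and $\tau=\operatorname{tr}Z$. Define $u_{-1}=0$, $u_0=1$ and $u_{j+1}=\tau u_j-u_{j-1}$, so that $Z^j=u_{j-1}Z-u_{j-2}$.

A direct computation gives $\beta(Z^{-1}Y)=\mu-\mu^{-1}$ and $\beta(Z^{-1}YZ)=\tau(\mu-\mu^{-1})$. Applying $\beta$ to the relation above and using $b\ge5$, we obtain
\[
u_{c+2}=-\frac{\mu^{b-3}-\mu^{3-b}}{\mu-\mu^{-1}}<-2 .
\]

On the other hand, let $v=(h0,1)^{T}$. For $1\le j\le c+1$ the vector $K^jv$ is a positive multiple of $(k^jh0,1)^T$, and $k^jh0<h0$. Since $\det(v,K^jv)=u_{j-1}\det(v,Kv)$, we get $u_1=\tau>0$ and $u_c>0$. If $\tau\ge2$, then $u_{c+2}>0$. If $\tau=2\cos\theta$, then $u_{c+2}=u_c+2\cos\bigl((c+2)\theta\bigr)>-2$. Both cases contradict the previous inequality.
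\end{proof}

\end{document}
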